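\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\imp}{\rightarrow}
\newcommand{\Ra}{\Rightarrow}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FLe}{\mathrm{FL_e}}
\newcommand{\FLew}{\mathrm{FL_{ew}}}
\newcommand{\FLec}{\mathrm{FL_{ec}}}
\newcommand{\HFLe}{\mathrm{HFL_e}}
\newcommand{\HFLew}{\mathrm{HFL_{ew}}}
\newcommand{\HFLelw}{\mathrm{HFL_{elw}}}
\newcommand{\MTL}{\mathrm{MTL}}
\newcommand{\IMTL}{\mathrm{IMTL}}
\newcommand{\SMTL}{\mathrm{SMTL}}
\newcommand{\UL}{\mathrm{UL}}
\newcommand{\Tower}{\textsc{Tower}}
\newcommand{\coNEXP}{\textrm{coNEXPTIME}}
\newcommand{\inb}{\mathrm{in}}
\newcommand{\outb}{\mathrm{out}}

\title{Tight Complexity Bounds for Hypersequent Substructural Logics with Weakening, and the Decidability of Uninorm Logic}
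\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the worst-case complexity of the extensions of $\FLew$ by analytic structural hypersequent rules. The hyper-Ackermannian upper bound for these logics was recently lowered to Ackermannian. We show that provability and deducibility are always in \Tower, and that a single sequent rule already makes provability \Tower-hard. In the second part of the paper we show that the fuzzy logic $\MTL$ is \coNEXP-complete, and that the upper bound holds for all of its analytic extensions. The geometric lemma behind this bound does not need weakening, and we use it to prove that uninorm logic is decidable.
\end{abstract}

\section{Introduction}

In classical and intuitionistic logic, a hypothesis may be reused (\emph{contraction}) or ignored (\emph{weakening}). Substructural logics withdraw one or both of these permissions. Starting from the commutative Full Lambek logic $\FLe$, which has neither, one obtains $\FLec$ by restoring contraction and $\FLew$ by restoring weakening. Most mathematical fuzzy logics extend the latter.

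The logic $\FLew$ is PSPACE-complete~\cite{HT}. Its extensions are harder to analyse, and many of them have no cut-free sequent calculus. Ciabattoni, Galatos and Terui~\cite{CGT08,CGT17} gave cut-free calculi for a large family of extensions by adding \emph{analytic structural rules} that act on \emph{hypersequents}, i.e.\ finite disjunctions of sequents.

Balasubramanian, Lang and Ramanayake~\cite{BLR} proved that every such extension of $\FLew$ is decidable, and placed the extensions of both $\FLew$ and $\FLec$ in the hyper-Ackermannian class $\mathbf F_{\omega^\omega}$. Balasubramanian, Greati and Ramanayake~\cite{BGR} lowered both bounds to the Ackermannian class $\mathbf F_\omega$. That settles the contraction case, because $\FLec$ is $\mathbf F_\omega$-complete~\cite{Urq}. It does not settle the weakening case.

To see the difficulty, consider the sequents $A^n,B\Ra F$. With weakening they become easier to prove as $n$ grows, and one would like to know the point after which further copies of $A$ make no difference. For counter systems, Rackoff~\cite{Rac} finds such a point by induction on the number of counters treated as unlimited. A hypersequent rule, however, passes formulas between components. A component with few unlimited formulas can then influence one with many, which threatens to make the induction circular.

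\textbf{In this work} we run such an induction on countermodels instead of proofs, where it goes through. We obtain the following.
\begin{itemize}
\item Provability and deducibility are in $\Tower=\mathbf F_3$ for every analytic structural rule extension with left weakening (Thm.~\ref{thm:tower}). This is optimal, even for provability and a single fixed sequent rule (Thm.~\ref{thm:towerhard}).
\item If the extension contains the communication rule, both problems are in \coNEXP{} (Thm.~\ref{thm:conexp}). The logics $\MTL$, $\SMTL$ and $\IMTL$ are \coNEXP-complete (Thm.~\ref{thm:mtl}).
\item Uninorm logic $\UL$ is decidable (Thm.~\ref{thm:ul}).
\end{itemize}

Related work: the closest results are those of~\cite{BLR,BGR}. They rest on length theorems for well-quasi-orders, combined in~\cite{BGR} with a Karp--Miller acceleration. Galatos \emph{et al.}~\cite{GGRS} extend the well-quasi-order method to knotted axioms and to deducibility. Lazi\'c and Schmitz~\cite{LS} proved that affine linear logic with exponentials is \Tower-complete, and Tanaka~\cite{Tan} proved the same for deducibility in $\FLew$.

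Three aspects of the results call for comment.

\subsubsection*{Lower bounds}
The hardness results of~\cite{LS,Tan} need exponentials or hypotheses in order to reuse the instructions of a machine. We have neither, so a structural rule must copy the instructions without copying the counters. We adapt the machines of~\cite{LS} so that each state depends on only three counters, and give a rule that has no effect on such states.

\subsubsection*{Nested sets}
In the presence of the communication rule, countermodels have the property known in threshold logic as complete monotonicity or $2$-asummability~\cite{Mur}. Such sets need not be half-spaces. We show that in dimension $d$ they are linearly separable on each residue class modulo $2(d+1)(d+3)$. The proof uses a rearrangement in the spirit of the Steinitz lemma. For the related theory of compatible orders on commutative monoids, see~\cite{EKMMW,Kho,DMS}.

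\subsubsection*{Fuzzy logics}
$\MTL$~\cite{EG} is the logic of left-continuous t-norms, and its complexity is a long-standing question~\cite{Han}. The best previous upper bound was Ackermannian~\cite{BGR}, and we know of no previous lower bound above coNP. Removing weakening from $\MTL$ gives $\UL$~\cite{MM}, whose decidability is listed as open in~\cite{BLR}.

\section{Preliminaries}

Formulas are built from variables and $\top,\bot,1,0$ using $\land,\lor,\cdot,\imp$, and $\lnot A$ abbreviates $A\imp0$. Vectors are compared coordinatewise. Put $T_0=1$ and $T_{j+1}=2^{T_j}$. The class \Tower{} consists of the problems decidable in time $T_{e(n)}$ for some elementary function $e$. Hardness for \Tower{} refers to elementary reductions~\cite{Sch}.

\subsection{Basic definitions from structural proof theory}

A \emph{sequent} $X\Ra\Pi$ consists of a finite multiset $X$ of formulas and a succedent $\Pi$, which is a formula or empty. A \emph{hypersequent} is a finite multiset of sequents, called its \emph{components} and separated by $|$. The calculus $\HFLe$ has rules (EW) and (EC), which add a component and delete a duplicate component. Its other rules are listed below. In every rule that we display, a side hypersequent $H$, shared by the premises and the conclusion, is left implicit.
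\begin{gather*}
A\Ra A\qquad \bot,X\Ra\Pi\qquad X\Ra\top\qquad 0\Ra{}\qquad {}\Ra1\\[3pt]
\frac{X\Ra\Pi}{1,X\Ra\Pi}\qquad\frac{X\Ra}{X\Ra0}\qquad
\frac{X,A,B\Ra\Pi}{X,A\cdot B\Ra\Pi}\qquad
\frac{X\Ra A\quad Y\Ra B}{X,Y\Ra A\cdot B}\\[3pt]
\frac{X,A\Ra\Pi\quad X,B\Ra\Pi}{X,A\lor B\Ra\Pi}\,(\lor\text{L})\qquad
\frac{X\Ra A_i}{X\Ra A_1\lor A_2}\qquad
\frac{X,A_i\Ra\Pi}{X,A_1\land A_2\Ra\Pi}\\[3pt]
\frac{X\Ra A\quad X\Ra B}{X\Ra A\land B}\,(\land\text{R})\qquad
\frac{X\Ra A\quad Y,B\Ra\Pi}{X,Y,A\imp B\Ra\Pi}\qquad
\frac{X,A\Ra B}{X\Ra A\imp B}
\end{gather*}
Adding left weakening (from $X\Ra\Pi$ infer $X,A\Ra\Pi$) gives $\HFLelw$. Further adding right weakening (from $X\Ra{}$ infer $X\Ra\Pi$) gives $\HFLew$.

An \emph{analytic structural rule}~\cite{CGT08} is built from $H$, multiset-variables and succedent-variables. We use only the following properties of such rules: each premise has one component besides $H$; every variable of a premise occurs in the conclusion; and each multiset-variable occurs exactly once in the conclusion. Right weakening is an example, and so is communication:
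\[
\frac{Y_1,X_1\Ra\Pi_1\qquad Y_2,X_2\Ra\Pi_2}{Y_1,X_2\Ra\Pi_1\mid Y_2,X_1\Ra\Pi_2}\,(\text{com})
\]
An \emph{analytic extension} adds finitely many such rules. Every analytic extension of $\HFLe$ is a calculus for an axiomatic extension of $\FLe$. Every extension of $\FLew$ by finitely many axioms from the level $\mathcal P_3$ of the substructural hierarchy has such a calculus~\cite{CGT08,CGT17}.

The calculi $\HFLe+(\text{com})$ and $\HFLew+(\text{com})$ are calculi for $\UL$ and $\MTL$. The logic $\SMTL$ is $\MTL$ plus the $\mathcal P_3$ axiom $\lnot(p\land\lnot p)$, and $\IMTL$ is $\MTL$ plus $\lnot\lnot p\imp p$.

\emph{Provability} asks whether a given hypersequent is derivable. For logics with left weakening, \emph{deducibility} asks whether a formula $A$ follows by modus ponens from the theorems and a given finite set $\Gamma$. By the local deduction theorem~\cite{GJKO}, this holds iff $\Gamma^n\Ra A$ is derivable for some $n$, where $\Gamma^n$ has $n$ copies of each member of $\Gamma$.

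\subsection{Refuting sets}

Fix an analytic extension $\HH$ of $\HFLe$ or $\HFLelw$. Let $\Omega$ be the set of subformulas of the input and $d=|\Omega|$. We write a sequent over $\Omega$ as a pair $(v,\Pi)$ with $v\in\nn^d$.

A \emph{ground rule} is obtained from a rule other than (EW) and (EC) by deleting $H$ and instantiating the formula- and succedent-variables so that all formulas of the conclusion lie in $\Omega$. The formulas of the premises then lie in $\Omega$ too. There are polynomially many ground rules. The components of the conclusion, and the premises, have the respective forms
\begin{equation}\label{eq:ground}
\Big(c_i+\sum_{x\in V_i}x,\ \Pi_i\Big)\qquad\text{and}\qquad\Big(p+\sum_x m_x x,\ \Pi\Big).
\end{equation}
Here the $V_i$ partition the multiset-variables, which range over $\nn^d$. Each $c_i$ is zero or a unit vector, $p\in\nn^d$, and $m_x\in\nn$. Fix an integer $\kappa\ge2$, depending only on $\HH$, that exceeds every $|V_i|$.

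\begin{definition}
A set $D$ of sequents over $\Omega$ is \emph{refuting} if every instance of a ground rule that has all components of its conclusion in $D$ has some premise in $D$. We write $D_\Pi=\{v:(v,\Pi)\in D\}$.
\end{definition}

In particular, a refuting set contains no initial sequent. The next lemma is a standard Lindenbaum argument.

\begin{lemma}\label{lem:refute}
A hypersequent $h$ over $\Omega$ is underivable iff some refuting set contains all its components.
\end{lemma}
\begin{proof}
If $D$ is refuting, then by induction on derivations every derivable hypersequent over $\Omega$ has a component outside $D$.

Conversely, let $h$ be underivable. Call a set consistent if no hypersequent with all its components in that set is derivable. By (EW) and (EC), the components of $h$ form a consistent set. Extend it to a maximal consistent set $D$ of sequents over $\Omega$. Suppose that an instance has its conclusion $g$ inside $D$ and all its premises $s_k$ outside $D$. By maximality, (EW) and (EC), there is a single $H$ inside $D$ such that every $H\mid s_k$ is derivable. Then $H\mid g$ is derivable, a contradiction.
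\end{proof}

\subsection{Algebraic semantics}

The calculi are sound for the corresponding bounded commutative residuated lattices with a constant $0$. The logics $\UL$, $\MTL$, $\SMTL$ and $\IMTL$ are complete for the totally ordered ones (\emph{chains})~\cite{GJKO,EG,MM}.

For the lower bounds we use affine phase semantics~\cite{Gir,Laf}. Let $G$ be a finite set of variables. We identify a \emph{monomial} $v\in\nn^G$ with the corresponding multiset, and with its product. Given a downward closed $E\subseteq\nn^G$, put
\[
X^\perp=\{y: x+y\notin E\text{ for all }x\in X\}.
\]
The sets $X=X^{\perp\perp}$, ordered by inclusion, form an $\FLew$-algebra $\mathbf A(E)$ with $X\cdot Y=(X+Y)^{\perp\perp}$, $\lnot X=X^\perp$ and $0=\nn^G\setminus E$. Interpret each variable $g$ as $\{g\}^{\perp\perp}$. A monomial $v$ then has the value $[v]=\{v\}^{\perp\perp}$, and every element is a join of such values. Unfolding the definitions gives:
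\begin{itemize}
\item[(P1)] $[v]\le[w_1]\lor\dots\lor[w_k]$ iff for all $y$, if $v+y\in E$ then some $w_i+y\in E$. In particular, $[v]=0$ iff $v\notin E$.
\item[(P2)] $[v]\le\lnot(\lnot[w]\cdot\lnot[w])$ iff for all $y,y'$, if $v+y+y'\in E$ then $w+y\in E$ or $w+y'\in E$.
\end{itemize}

\section{Hypersequent logics with weakening: upper bound}

In this section $\HH$ is an analytic extension of $\HFLelw$. Hence $D_\Pi$ is downward closed for every refuting set $D$.

Call $D$ \emph{$N$-bounded} if whether $(v,\Pi)\in D$ depends only on $\Pi$ and on the coordinatewise minimum $\min(v,N)$. For $S\subseteq\Omega$, let $v[S\mapsto t]$ be $v$ with all its coordinates in $S$ replaced by $t$.

\begin{definition}
A \emph{$(k,B)$-triple} is a triple $(S,v,\Pi)$ where $|S|=k$, and $v$ is zero on $S$ and has all entries below $B$. It \emph{spoils} the number $t$ if
\[
v[S\mapsto t]\in D_\Pi\quad\text{and}\quad v[S\mapsto\kappa t]\notin D_\Pi .
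\]
A \emph{ladder} for $D$ is a sequence of integers $N_1\ge\dots\ge N_d\ge N_{d+1}=1$ such that, for $1\le k\le d$, no $(k,N_{k+1})$-triple spoils $N_k$.
\end{definition}

\begin{lemma}[widening]\label{lem:widen}
A refuting set $D$ with a ladder $(N_k)$ is contained in an $N_1$-bounded refuting set.
\end{lemma}
\begin{proof}
Put $N_0=N_1$. Call $S$ a \emph{witness} for $(v,\Pi)$ if $v[S\mapsto N_{|S|}]\in D_\Pi$. Let $D'$ be the set of sequents that have a witness. Taking $S=\emptyset$ shows that $D\subseteq D'$, and each $D'_\Pi$ is downward closed. If $S$ is a witness for $(\min(v,N_1),\Pi)$, then $S\cup\{j:v_j>N_1\}$ is a witness for $(v,\Pi)$. Hence $D'$ is $N_1$-bounded.

Consider an instance of~\eqref{eq:ground} whose conclusion has all its components $(v^i,\Pi_i)$ in $D'$. Choose a maximal witness $S_i$ for each of them, and write $n_i=N_{|S_i|}$. The entries of $v^i$ outside $S_i$ are below $N_{|S_i|+1}$, for otherwise $S_i$ could be enlarged. The ladder condition therefore gives
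\begin{equation}\label{eq:room}
v^i[S_i\mapsto\kappa n_i]\in D_{\Pi_i},
\end{equation}
which is trivially true if $S_i=\emptyset$.

Form a new instance by replacing each $x\in V_i$ with $x[S_i\mapsto n_i]$. This is well defined because the $V_i$ are disjoint. The $i$-th component of the new conclusion agrees with $v^i$ outside $S_i$, and is at most $1+|V_i|n_i\le\kappa n_i$ on $S_i$. By~\eqref{eq:room} it lies in $D$. Hence some premise $(\tilde u,\Pi)$ of the new instance lies in $D$.

Let $(u,\Pi)$ be the corresponding premise of the old instance. Let $S$ be the union of those $S_i$ for which a variable of $V_i$ occurs in this premise. Outside $S$, the vectors $u$ and $\tilde u$ agree. On each such $S_i$, the entries of $\tilde u$ are at least $n_i\ge N_{|S|}$. Thus $u[S\mapsto N_{|S|}]\le\tilde u$, and $S$ is a witness for $(u,\Pi)$.
\end{proof}

\begin{lemma}\label{lem:criterion}
Suppose that every refuting set has a ladder with $N_1\le N$.
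\begin{enumerate}
\item[(i)] $h$ is underivable iff some $N$-bounded refuting set contains its components.
\item[(ii)] $A$ is not deducible from $\Gamma$ iff some $N$-bounded refuting set contains the sequent $\Gamma^N\Ra A$.
\item[(iii)] An $N$-bounded set is refuting iff the defining condition holds for the instances whose variables lie in $[0,N]^d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Lemmas~\ref{lem:refute} and~\ref{lem:widen} give (i). They also give (ii), since an $N$-bounded set containing $\Gamma^N\Ra A$ contains $\Gamma^n\Ra A$ for all $n\ge N$. For (iii), replacing each variable $x$ by $\min(x,N)$ does not change $\min(v,N)$ for any antecedent $v$ in~\eqref{eq:ground}.
\end{proof}

\begin{theorem}\label{thm:tower}
Provability and deducibility are in \Tower{} for every analytic extension of $\HFLelw$.
\end{theorem}
\begin{proof}
Let $D$ be refuting. We choose $N_d,\dots,N_1$ in this order. Given $B=N_{k+1}$, there are at most $m=(d+1)2^dB^d$ triples of type $(k,B)$. By downward closure, each spoils at most one of the numbers $B,\kappa B,\dots,\kappa^mB$. One of these numbers is therefore unspoiled, and we take it as $N_k$.

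Each step costs a fixed number of exponentials in $B+d+\kappa$. So $N_1\le N:=T_{cd}$ for a constant $c$ depending only on $\kappa$. By Lem.~\ref{lem:criterion} it suffices to try all $N$-bounded sets, which takes time elementary in $N$ and the size of the input.
\end{proof}

\section{Hypersequent logics with weakening: lower bound}

Consider the following analytic structural rule.
\[
\frac{Z,X,X,Y_1,\dots,Y_5\Ra\Pi\qquad\{Z,Y_i,Y_i\Ra\Pi\}_{1\le i\le5}}{Z,X,Y_1,\dots,Y_5\Ra\Pi}\,(\text{dup})
\]
It is sound in every algebra that satisfies
\begin{equation}\label{eq:dup}
x\,y_1\cdots y_5\ \le\ x^2y_1\cdots y_5\lor y_1^2\lor\dots\lor y_5^2 .
\end{equation}

We reduce from the following problem. The input is a number $K\ge1$ in unary and a Minsky machine $\mathcal M$ with two counters, whose transitions increment, decrement or zero-test a counter. A run is \emph{good} if the sum of the counters never exceeds $T_K$ and it ends in the state $q_f$ with the first counter zero. The question is whether there is a good run from $(q_0,0,0)$. This problem is \Tower-hard~\cite{Sch}; restricting to two counters costs only a fixed number of exponentials.

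\subsection{The encoding}

The variables are the \emph{guards} $g_1,\dots,g_5$, the \emph{states} (those of $\mathcal M$, and $P_j,P'_j,Z_i,C_j,C'_j$ as used below), and the following \emph{counters}, whose order will matter:
\[
a_0,\ a_1,\bar a_1,\ \dots,\ a_K,\bar a_K,\ c_1,c_2,\ b_K,\ b_{K-1},\bar b_{K-1},\ \dots,\ b_0,\bar b_0 .
\]
We also write $c_0$ for $a_K$. The \emph{instructions} are the following formulas, where $1\le j\le K$.

\smallskip\noindent\emph{Guard:} $g_1\cdots g_5\imp P_0a_0$, and $\lnot(g_i^2)$ for $1\le i\le5$.

\smallskip\noindent\emph{Producer:}
\[
P_{j-1}\imp P_ja_j,\quad P_ja_{j-1}\imp P'_j,\quad P'_ja_j\imp P'_j\bar a_j^2,\quad P'_j\imp P_j,\quad P_j\bar a_j\imp P_ja_j .
\]
\emph{Simulator:} a transition from $q$ to $q'$ that increments, decrements or tests counter $i\in\{1,2\}$ gives, respectively,
\[
qc_0\imp q'c_i,\qquad qc_i\imp q'c_0,\qquad q\imp q'\lor Z_i .
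\]
In addition, for $i\in\{1,2\}$ and $l\in\{0,1,2\}\setminus\{i\}$:
\[
P_K\imp q_0,\qquad q_f\imp Z_1,\qquad Z_ic_l\imp Z_ib_K,\qquad Z_i\imp C_K .
\]
\emph{Checker:}
\begin{gather*}
C_jb_j\imp C_{j-1},\qquad C_j\imp C'_j\bar b_{j-1}^2,\qquad C'_jb_{j-1}\imp C'_j\bar b_{j-1}^2,\\
C'_j\imp\lnot(\lnot C_j\cdot\lnot C_j),\qquad C_j\bar b_{j-1}\imp C_jb_{j-1},\qquad\lnot(C_0b_0).
\end{gather*}
The producer is a weak computer for $T_K$ in the sense of~\cite{MaMe}. The zero test by branching comes from~\cite{LMSS}, and the checker follows~\cite{LS}. Let $I$ be the $\land$-conjunction of all the instructions, and let $\sigma$ be the sequent $I,I,g_1,\dots,g_5\Ra{}$.

\begin{lemma}\label{lem:run}
If there is a good run from $(q_0,0,0)$, then $\sigma$ is derivable in $\HFLelw+(\mathrm{dup})$.
\end{lemma}
\begin{proof}
Call a monomial $v$ \emph{winning} if $I^n,v\Ra{}$ is derivable for some $n$. Multiples of winning monomials are winning, and so is $C_0b_0$. The logical rules give three further facts.
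\begin{itemize}
\item For an instruction $l\imp r$ between monomials, if $ry$ is winning then so is $ly$.
\item For a zero test, if $q'y$ and $Z_iy$ are winning then so is $qy$.
\item If $C_jy$ and $C_jy'$ are winning then so is $C'_jyy'$.
\end{itemize}

We show by induction on $j$ that $C_jb_j^{T_j}$ is winning. For $j\ge1$ put
\[
v_n=C_j\,b_j^{\,2^{T_{j-1}-n}}\,b_{j-1}^{\,n}\qquad(0\le n\le T_{j-1}).
\]
For $n=T_{j-1}$, the monomial $v_n$ rewrites to $C_{j-1}b_{j-1}^{T_{j-1}}$, which is winning. For smaller $n$, pass to $C'_j$, produce $2n+2$ copies of $\bar b_{j-1}$ in total, and split the counters evenly. Both halves rewrite to $v_{n+1}$. Hence $v_0=C_jb_j^{T_j}$ is winning.

It follows that $Z_iy$ is winning whenever the two counters $c_l$ with $l\ne i$ sum to $T_K$ in $y$. Represent a configuration $(q,m_1,m_2)$ by $q\,c_0^{T_K-m_1-m_2}c_1^{m_1}c_2^{m_2}$. By backward induction along the good run, $q_0c_0^{T_K}$ is winning.

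One round of the producer consumes one $a_{j-1}$ and doubles the number of copies of $a_j$. So $P_{j-1}a_{j-1}^{T_{j-1}}$ rewrites to $P_ja_j^{T_j}$, and $g_1\cdots g_5$ is winning.

Finally, for $n\ge2$, the rule (dup) with $X=I$ and $Z=I^{n-1}$ derives $I^n,g_1,\dots,g_5\Ra{}$ from $I^{n+1},g_1,\dots,g_5\Ra{}$. Its other premises are derivable using $\lnot(g_i^2)$. Repeating this step yields $\sigma$.
\end{proof}

\begin{lemma}\label{lem:norun}
If there is no good run from $(q_0,0,0)$, then $\sigma$ is underivable in $\HFLew+(\mathrm{dup})$.
\end{lemma}
\begin{proof}
We now write monomials additively, and use the name of a counter for its multiplicity. A vector of counters is \emph{safe} for a state if it vanishes on all counters after the \emph{last counter} of that state and satisfies the condition in the table.
\begin{center}
\begin{tabular}{l|l|l}
state & last counter & condition\\\hline
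$P_0$ & $a_0$ & $a_0\le1$\\
$P_j$ & $\bar a_j$ & $(a_j+\bar a_j)2^{a_{j-1}}\le T_j$\\
$P'_j$ & $\bar a_j$ & $(2a_j+\bar a_j)2^{a_{j-1}}\le T_j$\\
$q$ of $\mathcal M$ & $c_2$ & $c_0+c_1+c_2\le T_K$, and in case of equality\\
 & & there is no good run from $(q,c_1,c_2)$\\
$Z_i$ & $b_K$ & $b_K+\sum_{l\ne i}c_l<T_K$\\
$C_j$ & $\bar b_{j-1}$ & $b_j2^{b_{j-1}+\bar b_{j-1}}<T_j$\\
$C'_j$ & $\bar b_{j-1}$ & $b_j2^{b_{j-1}+\bar b_{j-1}/2}<2T_j$\\
$C_0$ & $\bar b_0$ & $b_0=0$
\end{tabular}
\end{center}
Safety is downward closed. Let $E$ be the downward closure of $g_1+\dots+g_5$ and of all $s+v$, where $s$ is a state and $v$ is safe for $s$.

$\blacktriangleright$ \emph{Every instruction has value $1$ in $\mathbf A(E)$.} We use (P1) and (P2). The guard instructions and $\lnot(C_0b_0)$ are immediate. No other instruction moves the last counter backwards or produces a counter beyond the new last one. So we only need to check that the conditions in the table are preserved.

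Before $P_{j-1}\imp P_ja_j$ we have $a_{j-1}\le T_{j-1}$ and $a_j=\bar a_j=0$. Afterwards the left side of the condition is $2^{a_{j-1}}\le T_j$. The other producer instructions do not increase the left side.

The instruction $P_K\imp q_0$ preserves safety by the hypothesis of the lemma. Increments and decrements preserve it because they keep the sum fixed and follow transitions of $\mathcal M$. At a zero test, the vector is safe for $Z_i$ unless $c_i=0$ and the sum is $T_K$, and in that case it is safe for $q'$. At $q_f$, either the sum is below $T_K$ or $c_1>0$, so the vector is safe for $Z_1$. The instructions for $Z_i$ are immediate.

If $C_jb_j\imp C_{j-1}$ applies, then $b_j\ge1$. Hence $b_{j-1}<T_{j-1}$, while all counters after $\bar b_{j-1}$ vanish, so the result is safe. Passing from $C_j$ to $C'_j$ at most doubles the left side, and the two transfers between $b_{j-1}$ and $\bar b_{j-1}$ leave it unchanged. Finally, suppose that a vector safe for $C'_j$ splits into two vectors that are unsafe for $C_j$. Let $n$ and $n'$ be their values of $b_{j-1}+\bar b_{j-1}$. Then
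\[
b_j\ \ge\ T_j(2^{-n}+2^{-n'})\ \ge\ 2T_j\,2^{-(n+n')/2}\ \ge\ 2T_j\,2^{-b_{j-1}-\bar b_{j-1}/2},
\]
a contradiction.

$\blacktriangleright$ \emph{$\mathbf A(E)$ satisfies~\eqref{eq:dup}.} Products distribute over joins, so it suffices to consider values of monomials. Let $u=z+x+y_1+\dots+y_5\in E$. By (P1), we need $u+x\in E$ or $z+2y_i\in E$ for some $i$.

If $u\le g_1+\dots+g_5$, then one of the six vectors $x,y_1,\dots,y_5$ is zero, and we are done. Otherwise $u\le s+v$ with $v$ safe for $s$. At most four coordinates are relevant: $s$, and the counters that occur in its condition. For each of them, mark one index $i$ for which $y_i$ is largest in that coordinate. Some $i$ is unmarked, and for it $2y_i\le y_1+\dots+y_5$ on the relevant coordinates. So $z+2y_i\le u$ on these coordinates. Moreover, $z+2y_i$ vanishes wherever $u$ does. Hence $z+2y_i\in E$.

Thus the calculus is sound for $\mathbf A(E)$. Since $I$ has value $1$ and $[g_1\cdots g_5]\ne0$, the sequent $\sigma$ fails there.
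\end{proof}

Together with Thm.~\ref{thm:tower}, the two lemmas give the following.

\begin{theorem}\label{thm:towerhard}
Provability is \Tower-complete for $\HFLelw+(\mathrm{dup})$ and for $\HFLew+(\mathrm{dup})$.
\end{theorem}

\section{Fuzzy logics with weakening: complexity}

\subsection{Nested sets}

Nothing in this subsection uses weakening. For $E\subseteq\nn^d$, write $x\preccurlyeq_E x'$ if $y+x'\in E$ implies $y+x\in E$ for all $y\in\nn^d$. This is a preorder compatible with addition. We call $E$ \emph{nested} if it is total. If $E$ is nested, then so are its complement and the sets $\{x:\rho+x\in E\}$ for $\rho\in\nn^d$.

For a refuting set $D$, write $x\preccurlyeq x'$ if $x\preccurlyeq_{D_\Pi}x'$ for every $\Pi$.

\begin{lemma}\label{lem:total}
If $\HH$ contains $(\mathrm{com})$ and $D$ is refuting, then $\preccurlyeq$ is total, so each $D_\Pi$ is nested. Moreover, the sets $D_\Pi$ are totally ordered by inclusion.
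\end{lemma}
\begin{proof}
By (com), we cannot have $(y+x',\Pi),(y'+x,\Pi')\in D$ together with $(y+x,\Pi),(y'+x',\Pi')\notin D$. This is the first claim. The case $y=y'=0$ is the second.
\end{proof}

Put $M=2(d+1)(d+3)$. A \emph{residue class} is a set $\rho+M\nn^d$ with $\rho\in\{0,\dots,M-1\}^d$.

\begin{lemma}[separation]\label{lem:sep}
If $E\subseteq\nn^d$ is nested and $Q$ is a residue class, then $Q\cap E$ and $Q\setminus E$ have disjoint convex hulls.
\end{lemma}
\begin{proof}
By translating we may assume that $\rho=0$. If the hulls meet, then they meet in a rational point. By Carath\'eodory's theorem, repeating vectors if necessary, there are $v_0,\dots,v_d,u_0,\dots,u_d\in\nn^d$ with $Mv_i\in E$ and $Mu_j\notin E$, and positive integers $\alpha_i,\beta_j$, such that
\[
\sum_i\alpha_i=\sum_j\beta_j=:L\qquad\text{and}\qquad\frac1L\sum_i\alpha_iv_i=\frac1L\sum_j\beta_ju_j=:z .
\]
Since $u_j\preccurlyeq_Ev_i$ would imply $Mu_j\in E$, we have $v_i\preccurlyeq_Eu_j$ for all $i,j$.

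Put $V=\sum_iv_i$, $U=\sum_ju_j$ and $c=d+3$. The vector $2cV$ is a sum of $M$ of the vectors $v_i$. So $2cV\preccurlyeq_EMv_i$ for the $\preccurlyeq_E$-greatest $v_i$, and hence $2cV\in E$. Symmetrically, $2cU\notin E$.

\smallskip\noindent\textbf{Claim.} If $y\ge cV$ and $y+v_i\in E$, then $y+u_j\in E$, for any $i$ and $j$.

\smallskip
Sort the $L$ pairs $(l,m)$ with $0\le l\le d$ and $0\le m<\alpha_l$ by increasing $m/\alpha_l$, beginning with $(i,0)$. Let $i_1,\dots,i_L$ be their first entries. If the $k$-th pair has ratio $s$, then the number $n_l$ of occurrences of $l$ among $i_1,\dots,i_k$ satisfies $s\alpha_l\le n_l\le s\alpha_l+1$. Summing over $l$ gives $sL\le k\le sL+d+1$. Therefore
\[
(k-d-1)\alpha_l/L\ \le\ n_l\ \le\ k\alpha_l/L+1 .
\]
Define $j_1=j,j_2,\dots,j_L$ in the same way from the $\beta_l$. The partial sums $V_k=v_{i_1}+\dots+v_{i_k}$ and $U_k=u_{j_1}+\dots+u_{j_k}$ satisfy $V_k\le kz+V$ and $U_k\ge(k-d-1)z$. As $z\le V$, it follows that $V_{k+1}-U_k\le(d+2)z+V\le cV$ for $0\le k<L$. Hence $y_k:=y+v_i+U_k-V_{k+1}$ lies in $\nn^d$.

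Put $z_k=y+v_i+U_k-V_k$. Then
\[
z_k=y_k+v_{i_{k+1}}\ \preccurlyeq_E\ y_k+u_{j_{k+1}}=z_{k+1}.
\]
So $y+u_j=z_1\preccurlyeq_Ez_L=y+v_i$, which proves the claim.

Start from $cV+cV\in E$ and replace the summands of the second copy one at a time. The claim yields $cV+cU\in E$. The same argument for the complement of $E$, starting from $cU+cU\notin E$, yields $cU+cV\notin E$. This is a contradiction.
\end{proof}

\subsection{Upper bound}

Let $\HH$ be an analytic extension of $\HFLelw+(\text{com})$.

\begin{lemma}\label{lem:shortladder}
There is a polynomial $p$, depending only on $\HH$, such that every refuting set $D$ has a ladder with $\log_2N_1\le2^{p(d)}$.
\end{lemma}
\begin{proof}
Given $B=N_{k+1}$ with $k\ge1$, put $\Lambda=\kappa(d+1)!\,B^d$. The \emph{candidates} for $N_k$ are the numbers $MB\Lambda^e$ with $e\in\nn$. We claim that the $(k,B)$-triples with a given $S$, a given $\Pi$ and a given residue of $v$ modulo $M$ together spoil at most $d$ candidates.

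Suppose instead that $(S,v_l,\Pi)$ spoils $t_l$, for candidates $t_0<\dots<t_d$. The $d+1$ vectors $(1,v_l)$ lie in a space of dimension at most $d$. By Cramer's rule there are integers $\lambda_l$, not all zero, with
\[
\textstyle\sum_l\lambda_l=0,\qquad\sum_l\lambda_lv_l=0,\qquad|\lambda_l|\le d!\,B^d .
\]
We may assume that the last nonzero coefficient $\lambda_r$ is positive. Then $r\ge1$, and
\begin{equation}\label{eq:gap}
\sum_{\lambda_l<0}|\lambda_l|\,\kappa t_l\ \le\ \Lambda t_{r-1}\ \le\ t_r\ \le\ \sum_{\lambda_l>0}\lambda_lt_l .
\end{equation}
All the vectors $v_l$, $v_l[S\mapsto t_l]$ and $v_l[S\mapsto\kappa t_l]$ lie in one residue class. Those of the first two kinds are in $D_\Pi$, and those of the third kind are not. Average the first two kinds over $\lambda_l>0$, and the third kind over $\lambda_l<0$, with weights $|\lambda_l|$. The three averages agree outside $S$ and are constant on $S$. By~\eqref{eq:gap}, the third lies on the segment between the first two. This contradicts Lem.~\ref{lem:sep} and proves the claim.

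Consequently some candidate with $e\le d(d+1)2^dM^d$ is unspoiled, and we take it as $N_k$. Then $1+\log_2N_k\le2^{q(d)}(1+\log_2N_{k+1})$ for a polynomial $q$ depending only on $\kappa$. Take $p(d)=d\,q(d)$.
\end{proof}

The bound on $N_1$ is doubly exponential, so we cannot afford to list a countermodel. Lem.~\ref{lem:sep} also provides a short description of it.

\begin{theorem}\label{thm:conexp}
Provability and deducibility are in \coNEXP{} for every analytic extension of $\HFLelw+(\mathrm{com})$.
\end{theorem}
\begin{proof}
Let $N=2^{2^{p(d)}}$, written in binary. By Lemmas~\ref{lem:criterion} and~\ref{lem:shortladder}, we must guess and verify an $N$-bounded refuting set $D$ containing certain given sequents.

For each $\Pi$ and each residue class $Q$, Lem.~\ref{lem:sep} gives an affine function that is $\ge1$ on $D_\Pi\cap Q\cap[0,N]^d$ and $\le0$ on the rest of $Q\cap[0,N]^d$. Its $d+1$ coefficients solve a system of linear inequalities with integer entries bounded by $N$. So they can be taken to be integers of bit-size polynomial in $d$ and $\log N$~\cite[Ch.~10]{Schr}. Guess these $(d+1)M^d$ functions. They have exponential total size and determine an $N$-bounded set. Check that this set contains the given sequents.

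It remains to check that no instance of a ground rule with variables in $[0,N]^d$ violates the refuting condition. Run through all ground rules. For each antecedent $v$ in the rule, run through all choices of the set $\{j:v_j\ge N\}$ and of the residue of $\min(v,N)$ modulo $M$. A rule has boundedly many components, so there are exponentially many cases. In each case, the existence of a violating instance is an integer linear program of exponential bit-size. It has $O(d)$ unknowns: the entries of the variables, and the quotients modulo $M$. Feasibility of a program of size $s$ in $n$ unknowns is decidable in time $n^{O(n)}s^{O(1)}$~\cite{Kan}. So the verification takes exponential time.
\end{proof}

\subsection{Lower bound}

An instance of \emph{succinct 3SAT} is a circuit that maps each $c\in\{0,1\}^n$ to a clause of three literals over variables $x_i$, $i\in\{0,1\}^n$. Deciding whether these clauses are jointly satisfiable is NEXPTIME-complete~\cite[Ch.~20]{Pap}. Our reduction exploits the fact that a chain must decide exponentially many comparisons between monomials. We use these comparisons as truth values.

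\subsubsection*{From clauses to rows}
There are four \emph{registers} $k\in\{0,1,2,3\}$. A \emph{name} is an element of $\{0,1\}^n\times\{0,\dots,4\}$, coded in binary. A \emph{row} is a pair $r=(c,t)\in\{0,1\}^n\times\{0,1,2,3\}$. For each register $k$, the row has a name $\nu_k(r)$ and bits $\inb_k(r)$ and $\outb_k(r)$. By default $\nu_k(r)=r$ and both bits are $0$. The exceptions are these.
\begin{itemize}
\item In row $(c,0)$ we set $\outb_1=\outb_2=\outb_3=1$.
\item In row $(c,t)$ with $t\ge1$, let the $t$-th literal of clause $c$ assert that $x_i=b$. We set $(\nu_0,\inb_0,\outb_0)=((i,4),1-b,b)$ and $(\nu_t,\inb_t,\outb_t)=((c,0),1,0)$.
\end{itemize}
An \emph{assignment} gives a bit $\alpha(k,\nu)$ to each register and name. It \emph{satisfies $r$ at $k$} if $\inb_k(r)\ne\outb_k(r)=\alpha(k,\nu_k(r))$.

Row $(c,0)$ thus says that some literal of $c$ is selected, and row $(c,t)$ says that the $t$-th literal is true if it is selected. So the instance is satisfiable iff some assignment satisfies every row at some register.

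In a register $k\ge1$, only the rows $(c,0)$ and $(c,k)$ share a name. In register $0$, only rows with $t\ge1$ share names. Hence
\begin{equation}\label{eq:linear}
\text{distinct rows have the same name in at most one register.}
\end{equation}

\subsubsection*{From rows to monomials}
Take a polynomial-size circuit of fan-in two that computes all the $\nu_k,\inb_k,\outb_k$ from $r$, with each output bit on its own wire. The \emph{positions} are its wires and four new symbols $f_0,\dots,f_3$. The \emph{slots} $S_1,\dots,S_m$ are the following sets of positions: all sets of one, two or three wires; the sets $\{f_k\}$; and the sets $\{f_k,j\}$ with $j$ a wire of $\nu_k$. A \emph{letter} of a slot $S$ is a map $S\to\{0,1\}$ that respects every gate whose wires all lie in $S$.

A row $r$ and a vector $s\in\{0,1\}^4$ give values to all positions, with $f_k$ receiving $s_k$. The \emph{word} $w(r,s)$ is the sum of the restrictions of these values to all the slots. It has the form
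\begin{equation}\label{eq:word}
w(r,s)=w_*(r)+\sum_kR_k(\nu_k(r),s_k),
\end{equation}
where $R_k(\nu,b)$ collects the letters of the slots that contain $f_k$. Note that $R_k(\nu,b)$ determines $\nu$ and $b$, and shares no letter with $R_k(\nu,1-b)$.

A \emph{check} is a triple $(S,S',j)$, where $S\ne S'$ are slots and $j\in S\cap S'$. It is \emph{used} by the letters $a$ of $S$ with $a(j)=1$, and by the letters $a$ of $S'$ with $a(j)=0$. Let $\gamma(a)$ be the sum of the checks used by $a$. A choice of one letter per slot uses no check twice iff the letters agree on common positions, that is, iff they form a word. In that case every check is used exactly once.

The propositional variables are the letters, the checks, and the \emph{controls} $p_0,\dots,p_m,q_0,\dots,q_m,o$. For $s\in\{0,1\}^4$, let $\pi^{\inb}_s$ be the sum of the eight letters of singleton slots that give the value $s_k$ to both $f_k$ and the wire $\inb_k$, for each $k$. Define $\pi^{\outb}_s$ likewise. The \emph{moves} are
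\begin{align*}
p_{t-1}+\gamma(a)&\imp p_t+a, & q_t+a&\imp q_{t-1}+\gamma(a) &&(a\text{ a letter of }S_t),\\
p_m+\pi^{\inb}_s&\imp o+\pi^{\inb}_s, & o+\pi^{\outb}_s&\imp q_m+\pi^{\outb}_s &&(s\in\{0,1\}^4).
\end{align*}
Let $\mathit{start}$ be $p_0$ plus all the checks, and let $\mathit{end}$ be $q_0$ plus all the checks. Let $J$ be the product of the formulas $\mu\land1$ over all moves $\mu$. The formula
\[
\Theta\ =\ (J\cdot\mathit{start})\imp\mathit{end}
\]
is computable in polynomial time.

\begin{lemma}\label{lem:unsat}
If the instance is unsatisfiable, then $\Theta$ is a theorem of $\UL$.
\end{lemma}
\begin{proof}
Fix a valuation in a $\UL$-chain; the inequalities below are between values. Choose each bit $b=\alpha(k,\nu)$ so that $R_k(\nu,b)\le R_k(\nu,1-b)$. Some row $r$ is satisfied at no register. For each $k$, then, either $\inb_k(r)=\outb_k(r)$ or $\inb_k(r)=\alpha(k,\nu_k(r))$. By~\eqref{eq:word}, $w(r,\inb(r))\le w(r,\outb(r))$.

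The moves rewrite $\mathit{start}$ to $o+w(r,\inb(r))$, and $o+w(r,\outb(r))$ to $\mathit{end}$. No move is used twice, and the unused factors of $J$ are at most $1$. Hence $J\cdot\mathit{start}\le\mathit{end}$.
\end{proof}

\begin{lemma}\label{lem:sat}
If the instance is satisfiable, then $\Theta$ fails in an $\IMTL$-chain.
\end{lemma}
\begin{proof}
Let $\alpha$ satisfy each row $r$ at a register $k(r)$.

Give every variable a nonzero \emph{degree}. This is a vector with one coordinate for each slot, one for each check, and one more, called $*$. A check has itself as degree, and a letter $a$ of $S$ has degree $S+\gamma(a)$. The control $o$ has degree $*$, and both $p_t$ and $q_t$ have degree $*+S_{t+1}+\dots+S_m$. Extend the degree additively to monomials. The two sides of each move have the same degree, and $\mathit{start}$ and $\mathit{end}$ both have the all-ones degree $\mathbf 1$.

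A monomial of degree $\mathbf 1$ contains exactly one control. If this control is $o$, then the monomial has one letter per slot, and these letters use no check twice. So they form a word, which uses every check, and the monomial equals $o+w(r,s)$ for some $r$ and $s$.

Let $E$ consist of
\begin{itemize}
\item the monomials whose degree is lexicographically below $\mathbf 1$,
\item the monomials of degree $\mathbf 1$ that contain some $p_t$, and
\item the monomials $o+w(r,s)$ with $s_{k(r)}\ne\outb_{k(r)}(r)$.
\end{itemize}
Deleting a variable lowers the degree, so $E$ is downward closed. Since $o+w(r,\inb(r))\in E$ and $o+w(r,\outb(r))\notin E$ for every $r$, all moves lead from $E$ into $E$. Also $\mathit{start}\in E$ and $\mathit{end}\notin E$. By (P1), $\Theta$ fails in $\mathbf A(E)$.

This algebra satisfies $\lnot\lnot x=x$. Its elements are intersections of sets $\{y\}^\perp$, so it is a chain if $E$ is nested. Suppose that $E$ is not nested. Then there are $v,v'\in E$ and $u,u'\notin E$ with $v+v'=u+u'$. Comparing degrees shows that all four have degree $\mathbf 1$. Since $v,v'$ contain no $q_t$ and $u,u'$ contain no $p_t$, all four have the form $o+w(\cdot,\cdot)$.

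In each slot, $v,v'$ carry the same pair of letters as $u,u'$. If $v$ and $v'$ have the same row, then all four do. Otherwise, pick a wire $j$ on which $v$ and $v'$ differ, and swap $u$ with $u'$ if necessary so that $u$ agrees with $v$ on $j$. The slots $\{j,j'\}$ then show that $u$ agrees with $v$ on every wire, and likewise $u'$ with $v'$. In either case $u,v$ have a common row $r$, and $u',v'$ have a common row $r'$.

Let $k=k(r)$, $\nu=\nu_k(r)$ and $b=\alpha(k,\nu)$. Then $u$ contains $R_k(\nu,b)$, whereas $v$ contains $R_k(\nu,1-b)$. Since $v+v'=u+u'$, the monomial $v'$ must contain $R_k(\nu,b)$. In particular $\nu_k(r')=\nu_k(r)$. Symmetrically, $r$ and $r'$ have the same name in register $k(r')$. If $k(r')\ne k$, then~\eqref{eq:linear} gives $r=r'$, which is absurd. So $k(r')=k$ and $\outb_k(r')=\alpha(k,\nu)=b$. But $v'$ has $s_k=b$, so $v'\notin E$. This is a contradiction.
\end{proof}

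\begin{theorem}\label{thm:mtl}
Every logic that contains $\UL$ and is contained in $\IMTL$ or in $\SMTL$ is \coNEXP-hard under polynomial-time reductions. Theoremhood and deducibility in $\MTL$, $\SMTL$ and $\IMTL$ are \coNEXP-complete.
\end{theorem}
\begin{proof}
Hardness follows from Lemmas~\ref{lem:unsat} and~\ref{lem:sat}. For $\SMTL$, add to the chain of Lem.~\ref{lem:sat} a new absorbing least element that interprets $0$ and $\bot$. The result is an $\SMTL$-chain. The value of $\Theta$ is unchanged, since it mentions neither constant.

Thm.~\ref{thm:conexp} gives the upper bound for $\MTL$ and $\SMTL$. Finally, $\IMTL$ reduces to $\MTL$ by the usual translation that prefixes each subformula with $\lnot\lnot$. Indeed, the $\lnot\lnot$-closed elements of an $\MTL$-chain form an $\IMTL$-chain when each operation is followed by $\lnot\lnot$, and $\lnot\lnot$ is the identity on $\IMTL$-chains.
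\end{proof}

\section{Uninorm logic: decidability}

Let $\HH=\HFLe+(\text{com})$. Refuting sets need no longer be downward closed, but Lemmas~\ref{lem:refute}, \ref{lem:total} and~\ref{lem:sep} still apply. A set is \emph{semilinear} if it is a finite union of \emph{linear sets} $p+\nn r_1+\dots+\nn r_k$. These are exactly the sets definable in Presburger arithmetic~\cite{GS}. We shall find a refuting set all of whose $D_\Pi$ are semilinear, by removing irrational slopes from the separating hyperplanes.

A \emph{cell} is a pair $(Q,\Pi)$ of a residue class and a succedent. A \emph{description} of $D$ on this cell is a list $\ell_1,\dots,\ell_n$ of $\qq$-linear maps $\qq^{1+d}\to\rr$ with two properties.
\begin{itemize}
\item For $x\in Q$: $x\in D_\Pi$ iff some $\ell_i(1,x)$ is nonzero and the first such value is positive.
\item The subspaces $V_0=\qq^{1+d}$ and $V_i=V_{i-1}\cap\ker\ell_i$ strictly decrease. In particular $n\le d+1$.
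\end{itemize}

\begin{lemma}\label{lem:descr}
A refuting set has a description on every cell.
\end{lemma}
\begin{proof}
Having chosen $\ell_1,\dots,\ell_i$, let $Z=\{x\in Q:(1,x)\in V_i\}$. If $Z$ is disjoint from $D_\Pi$, stop. Otherwise, if $Z\subseteq D_\Pi$, take $\ell_{i+1}(t,x)=t$. In the remaining case, $Z\cap D_\Pi$ and $Z\setminus D_\Pi$ are nonempty and have disjoint convex hulls by Lem.~\ref{lem:sep}. By proper separation~\cite[Thm.~11.3]{Roc}, some affine function is $\ge0$ on the first set, $\le0$ on the second, and not identically zero on $Z$. Take it as $\ell_{i+1}(1,\cdot)$.
\end{proof}

\begin{lemma}\label{lem:semilinear}
If $h$ is underivable, then its components lie in a refuting set $D$ such that every $D_\Pi$ is semilinear.
\end{lemma}
\begin{proof}
Choose a refuting set $D$ containing the components of $h$, and a description on each cell, so that the total length of the descriptions is as large as possible. Suppose that some $D_\Pi$ is not semilinear. We shall increase the total length.

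$\blacktriangleright$ \emph{An irrational slope.} For some cell $(Q,\Pi)$ and some $i$, the set
\[
\{x\in Q:(1,x)\in V_{i-1},\ \ell_i(1,x)>0\}
\]
is not semilinear. Put $K=\{r\in M\nn^d:(0,r)\in V_{i-1}\}$ and $w(r)=-\ell_i(0,r)$. By Dickson's lemma, the monoid $K$ is finitely generated, and the displayed set is a finite union of sets $p+\{r\in K:w(r)<\ell_i(1,p)\}$ with $p\in Q$ and $(1,p)\in V_{i-1}$. These sets would be semilinear if $w\ge0$ on $K$, if $w\le0$ on $K$, or if $w(K)$ lay in a cyclic group. So $w(K)$ is a submonoid of $\rr$ that has elements of both signs and lies in no cyclic group. It is therefore dense. Being finitely generated, it spans a $\qq$-space of dimension at least two.

Fix one such $p$. If $r,r'\in K$ and $w(r)<w(r')$, then density gives $r''\in K$ with $w(r+r'')<\ell_i(1,p)<w(r'+r'')$. So $p+r''+r\in D_\Pi$ and $p+r''+r'\notin D_\Pi$. By Lem.~\ref{lem:total}, $r\preccurlyeq r'$.

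For an arbitrary sequent $s$ over $\Omega$, let $s+r$ be the result of adding $r$ to its antecedent, and define
\[
f(s)=\sup\{w(r):r\in K,\ s+r\in D\}\in[-\infty,+\infty].
\]
By the previous paragraph, for all $r\in K$,
\begin{equation}\label{eq:cut}
w(r)<f(s)\ \text{ implies }\ s+r\in D,\qquad w(r)>f(s)\ \text{ implies }\ s+r\notin D .
\end{equation}

$\blacktriangleright$ \emph{The shape of $f$.} Call a cell \emph{active} if $f(s_0)$ is finite for some sequent $s_0$ in it. The cell considered above is active. Take any active cell, with description $(\ell'_j)$ and subspaces $(V'_j)$.

Adding an element of $K$ does not change the cell, and $s_0+K$ meets both $D$ and its complement. So there is a least $j$ for which $w'(r):=-\ell'_j(0,r)$ is not identically zero on $K$. If the antecedent $x$ of a sequent $s$ in the cell has $(1,x)\notin V'_{j-1}$, then $s+K$ lies inside $D$ or outside $D$, and $f(s)=\pm\infty$. In particular, the antecedent $x_0$ of $s_0$ has $(1,x_0)\in V'_{j-1}$.

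Apply~\eqref{eq:cut} to $s_0$ and large multiples of $r$. This shows that $w(r)>0$ implies $w'(r)\ge0$, and that $w(r)<0$ implies $w'(r)\le0$. Now let $w(r)>0>w(r')$. Using these implications for $mr+nr'$, with $m/n$ approaching $-w(r')/w(r)$ from either side, we get $w'(r)/w(r)=w'(r')/w(r')$. By additivity, $w'$ is a positive multiple of $w$ on all of $K$.

Rescale $\ell'_j$ so that $w'=w$ on $K$. By density, on this cell $f$ equals $\ell'_j(1,x)$ whenever $(1,x)\in V'_{j-1}$, and it is infinite elsewhere.

$\blacktriangleright$ \emph{The rules.} By Lem.~\ref{lem:total}, any two sets $D_A,D_B$ are comparable under inclusion, and any two formulas are comparable under $\preccurlyeq$. So we can drop one premise from each ground rule ($\land$R) and ($\lor$L) while keeping $D$ refuting. A set that is refuting for these stronger rules is refuting for the original ones.

In every ground rule with premises, each variable now occurs once in the conclusion and once among the premises. View the variables as the edges of a bipartite graph between the components of the conclusion and the premises. By inspection, this graph is connected.

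Consider an instance in which $f>-\infty$ on the conclusion and $f<+\infty$ on the premises. We claim that all these values are finite, and that the \emph{defect}
\[
\delta=\sum_{s\text{ a premise}}f(s)-\sum_{s\text{ in the conclusion}}f(s)
\]
is nonnegative. If not, we can label the vertices with reals that are below $f$ on the conclusion, above $f$ on the premises, and have the same total on both sides. Solving along a spanning tree gives reals $t_x$ on the edges whose sum at each vertex is its label. Choose $r_x\in K$ with $w(r_x)$ sufficiently close to $t_x$, and replace each $x$ by $x+r_x$. By~\eqref{eq:cut}, the new instance has its conclusion inside $D$ and no premise in $D$, a contradiction.

By the shape of $f$, the instances on which $f$ is finite form finitely many linear sets, and $\delta$ is affine on each of them. As $\delta\ge0$, it is nonnegative at each base point and does not decrease along any period. So there is a finite set $\Xi$ of positive reals such that every defect is an $\nn$-linear combination of elements of $\Xi$. Add to $\Xi$ one positive value of $w$. Also add all finite nonzero values $|f(s)|$, where $s$ is a component of $h$ or an initial sequent $A\Ra A$, $0\Ra{}$ or ${}\Ra1$ over $\Omega$.

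$\blacktriangleright$ \emph{The perturbation.} The values of the maps in all the descriptions span a finite-dimensional $\qq$-space $W\subseteq\rr$, and we may take $\Xi\subseteq W$. Sending a basis of $W$ to nearby rationals gives a $\qq$-linear map $\varphi:W\to\qq$ that is positive on $\Xi$. Put $\varphi(\pm\infty)=\pm\infty$ and
\[
D'=\{s:\varphi(f(s))>0\}\ \cup\ \{s\in D:\varphi(f(s))=0\}.
\]
By~\eqref{eq:cut} with $r=0$, the sets $D$ and $D'$ agree at $s$ whenever $\varphi(f(s))$ is zero or has the sign of $f(s)$. This covers the components of $h$ and all initial sequents, since $f=-\infty$ on the initial sequents for $\bot$ and $\top$.

Suppose that an instance of a rule with premises has its conclusion inside $D'$ and no premise in $D'$. Then $\varphi\circ f\ge0$ on the conclusion and $\varphi\circ f\le0$ on the premises. So the claim above applies, and $\varphi(\delta)\ge0$. Hence $\varphi\circ f$ vanishes on every sequent of the instance. Then $D$ and $D'$ agree on these sequents, which contradicts the fact that $D$ is refuting. So $D'$ is refuting.

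On an inactive cell, $D'$ agrees with $D$. On an active cell, we describe $D'$ by inserting $\varphi\circ\ell'_j$ just before $\ell'_j$. The subspaces still strictly decrease. Indeed, $\ell'_j(V'_{j-1})$ contains $w(K)$. So the rational-valued map $\varphi\circ\ell'_j$ is nonzero on $V'_{j-1}$, and its kernel there is a hyperplane. This hyperplane contains $V'_j$, which has codimension at least two in $V'_{j-1}$. The total length has therefore increased, a contradiction.
\end{proof}

\begin{theorem}\label{thm:ul}
Uninorm logic is decidable.
\end{theorem}
\begin{proof}
Given $h$, enumerate in parallel all derivations and all families $(D_\Pi)$ of semilinear sets. The statement that such a family is refuting and contains the components of $h$ is a sentence of Presburger arithmetic, so it can be decided. By Lemmas~\ref{lem:refute} and~\ref{lem:semilinear}, exactly one of the two searches succeeds.
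\end{proof}

\section{Conclusion}

The worst-case complexity of the analytic extensions is now known in both of the settings of~\cite{BLR}. It is Ackermannian with contraction~\cite{Urq,BGR}, and \Tower{} with weakening. Within the second family, the communication rule lowers the worst case to \coNEXP, and $\MTL$ attains it. It would be interesting to characterise the analytic rules that lead to an elementary bound.

We have not determined the complexity of $\UL$. It is \coNEXP-hard by Thm.~\ref{thm:mtl}, but the proof of Lem.~\ref{lem:semilinear} gives no bound on the size of the semilinear sets. A quantitative form of that lemma is the natural next step.

\begin{thebibliography}{99}\small
\bibitem{BGR} A.~R. Balasubramanian, V. Greati, R. Ramanayake. Hypersequent calculi have Ackermann complexity. \emph{LICS 2026}. arXiv:2602.19229.
\bibitem{BLR} A.~R. Balasubramanian, T. Lang, R. Ramanayake. Decidability and complexity in weakening and contraction hypersequent substructural logics. \emph{LICS 2021}.
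\bibitem{CGT08} A. Ciabattoni, N. Galatos, K. Terui. From axioms to analytic rules in nonclassical logics. \emph{LICS 2008}.
\bibitem{CGT17} A. Ciabattoni, N. Galatos, K. Terui. Algebraic proof theory: hypersequents and hypercompletions. \emph{Ann. Pure Appl. Logic} 168, 2017.
\bibitem{DMS} J. Draisma, G. Metcalfe, S. Santschi. The space of preorders on a commutative monoid. arXiv:2607.07473, 2026.
\bibitem{EG} F. Esteva, L. Godo. Monoidal t-norm based logic: towards a logic for left-continuous t-norms. \emph{Fuzzy Sets Syst.} 124, 2001.
\bibitem{EKMMW} K. Evans, M. Konikoff, J.~J. Madden, R. Mathis, G. Whipple. Totally ordered commutative monoids. \emph{Semigroup Forum} 62, 2001.
\bibitem{GGRS} N. Galatos, V. Greati, R. Ramanayake, G. St.~John. Complexities of well-quasi-ordered substructural logics. arXiv:2504.21674, 2025.
\bibitem{GJKO} N. Galatos, P. Jipsen, T. Kowalski, H. Ono. \emph{Residuated Lattices: An Algebraic Glimpse at Substructural Logics}. Elsevier, 2007.
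\bibitem{GS} S. Ginsburg, E. Spanier. Semigroups, Presburger formulas, and languages. \emph{Pacific J. Math.} 16, 1966.
\bibitem{Gir} J.-Y. Girard. Linear logic. \emph{Theor. Comput. Sci.} 50, 1987.
\bibitem{Han} Z. Hanikov\'a. Complexity of some language fragments of fuzzy logics. \emph{Soft Comput.} 21, 2017.
\bibitem{HT} R. Hor\v{c}\'{\i}k, K. Terui. Disjunction property and complexity of substructural logics. \emph{Theor. Comput. Sci.} 412, 2011.
\bibitem{Kan} R. Kannan. Minkowski's convex body theorem and integer programming. \emph{Math. Oper. Res.} 12, 1987.
\bibitem{Kho} A. Khovanskii. Total order compatible with addition on commutative semigroups. arXiv:2210.12835, 2022.
\bibitem{Laf} Y. Lafont. The finite model property for various fragments of linear logic. \emph{J. Symb. Log.} 62, 1997.
\bibitem{LS} R. Lazi\'c, S. Schmitz. Non-elementary complexities for branching VASS, MELL, and extensions. \emph{ACM Trans. Comput. Log.} 16, 2015.
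\bibitem{LMSS} P. Lincoln, J. Mitchell, A. Scedrov, N. Shankar. Decision problems for propositional linear logic. \emph{Ann. Pure Appl. Logic} 56, 1992.
\bibitem{MaMe} E. Mayr, A. Meyer. The complexity of the finite containment problem for Petri nets. \emph{J. ACM} 28, 1981.
\bibitem{MM} G. Metcalfe, F. Montagna. Substructural fuzzy logics. \emph{J. Symb. Log.} 72, 2007.
\bibitem{Mur} S. Muroga. \emph{Threshold Logic and Its Applications}. Wiley, 1971.
\bibitem{Pap} C. Papadimitriou. \emph{Computational Complexity}. Addison-Wesley, 1994.
\bibitem{Rac} C. Rackoff. The covering and boundedness problems for vector addition systems. \emph{Theor. Comput. Sci.} 6, 1978.
\bibitem{Roc} R.~T. Rockafellar. \emph{Convex Analysis}. Princeton University Press, 1970.
\bibitem{Sch} S. Schmitz. Complexity hierarchies beyond Elementary. \emph{ACM Trans. Comput. Theory} 8, 2016.
\bibitem{Schr} A. Schrijver. \emph{Theory of Linear and Integer Programming}. Wiley, 1986.
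\bibitem{Tan} H. Tanaka. Tower-complete problems in contraction-free substructural logics. arXiv:2201.02496, 2022.
\bibitem{Urq} A. Urquhart. The complexity of decision procedures in relevance logic II. \emph{J. Symb. Log.} 64, 1999.
\end{thebibliography}

\end{document}
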